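\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cor}[main]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}

\begin{document}

\title[Rota's basis conjecture up to a small additive error]{Rota's basis conjecture up to a small additive error:\\ covering with $n+O(\log^2 n)$ transversal bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rota's basis conjecture asserts that any $n$ bases of a matroid of rank $n$ can be repartitioned into $n$ transversal bases. We prove that they can always be covered by $n+O(\log^2 n)$ transversal bases. The best previous bound was $n+O(n^{4/5}\log^{1/5}n)$. We also prove that there are always $n-O(\sqrt n\log^3 n)$ disjoint transversal bases, where the best previous bound was $(1-o(1))n$. Finally, if a set $E$ is a union of $k$ independent sets in each of two matroids, then $k$ common independent sets cover all but $O(\lceil |E|/k\rceil\log k)$ of its elements.
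\end{abstract}

\maketitle

\section{Introduction}

Let $B_1,\dots,B_n$ be disjoint bases of a matroid $M$ of rank $n$ on the set $E=B_1\cup\dots\cup B_n$. Repeated vectors are treated as distinct parallel elements. We call the sets $B_i$ \emph{rows}. A set is \emph{rainbow} if it meets every row at most once, and a \emph{transversal} if it meets every row exactly once. Rota conjectured in 1989 that $E$ can be partitioned into $n$ transversal bases \cite{HR}.

\subsection*{Previous results}
For vector spaces of even dimension in characteristic zero, the conjecture follows from the Alon--Tarsi conjecture on Latin squares \cite{HR,Onn}. That conjecture is known when $n\pm1$ is an odd prime \cite{Dr,Gl}. For odd $n$, Aharoni and Kotlar \cite{AK} obtained $n-1$ disjoint transversal bases from a similar hypothesis on Latin squares. For general $n$ and general matroids, progress has been measured in three ways.

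\emph{Covering.} Aharoni and Berger \cite{AB} covered $E$ by $2n$ transversal bases. Montgomery and Sauermann \cite{MS} reduced this to $(1+o(1))n$. Arndt, Moseley, Pruhs, Swamy and Zlatin \cite{AMPSZ} obtained $n+O(n^{4/5}\log^{1/5}n)$.

\emph{Packing.} Dong and Geelen \cite{DG} found $\Omega(n/\log n)$ disjoint transversal bases. Buci\'c, Kwan, Pokrovskiy and Sudakov \cite{BKPS} found $(1/2-o(1))n$, and Montgomery and Sauermann \cite{MS} found $(1-o(1))n$.

\emph{Uncovered elements.} Pokrovskiy \cite{Po} showed that $n$ rainbow independent sets can cover all but $o(n^2)$ elements. The bound of \cite{AMPSZ} improves this to $O(n^{9/5}\log^{1/5}n)$. For vector spaces in characteristic zero, a result of Ercan \cite[Corollary 10]{Er} gives $O(n^{1.52})$.

\subsection*{New results}
We improve all three bounds, for every matroid. All implied constants are absolute.

\begin{main}\label{A}
Any $n$ bases of a matroid of rank $n$ can be covered by $n+O(\log^2 n)$ transversal bases.
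\end{main}

\begin{main}\label{B}
Any $n$ bases of a matroid of rank $n$ have $n-O(\sqrt n\log^3 n)$ disjoint transversal bases.
\end{main}

\begin{main}\label{C}
Suppose that a finite set $E$ is a union of $k$ independent sets in each of two matroids. Then there are $k$ disjoint common independent sets that cover all but at most $18\lceil |E|/k\rceil\log_2(4k)$ elements of $E$.
\end{main}

Take $k=n$ in Theorem~\ref{C}, and let the second matroid be the partition matroid of the rows. Filling the empty positions with the uncovered elements gives the following. It also applies to the \emph{scrambled} version of Rota's problem \cite[Section 4]{AK}, in which the rows need not be bases.

\begin{cor}
Suppose the union of $n$ disjoint bases of a rank-$n$ matroid is divided arbitrarily into $n$ rows of size $n$. Then it can be partitioned into $n$ transversals whose ranks sum to at least $n^2-18n\log_2(4n)$.
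\end{cor}

We do not prove Rota's conjecture itself, and we do not know whether the error in Theorem~\ref{B} can be made polylogarithmic.

\subsection*{Method}
For Theorems~\ref{A} and~\ref{C} we remove one basis at a time by rounding a fractional solution, and we keep the remainder an exact union of bases. The main observation is that a flat that becomes tight for the remainder stays tight for the rest of the process. A chain of flats has length at most $n$. So the remainder imposes only $O(n)$ new linear constraints over \emph{all} the steps together, and we pay logarithmically many elements for each. The same accounting works inside each flat, which keeps the lost elements from concentrating in a set of small rank.

Chains of tight sets are a standard tool of iterated rounding (see \cite{LOSZ}), and long alternating paths are cut in a similar spirit in work on budgeted matchings \cite{GRSZ}. As in \cite{MS}, the cover is finished with a theorem of Aharoni and Berger.

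The proof of Theorem~\ref{B} is separate and probabilistic. Different groups of transversals visit the rows in different orders, following a binary schedule. The rule for distributing one row is in the style of online matching algorithms \cite{CW}. The last step uses the random sampling idea of \cite{DG}.

\section{Tools}

We write $r$ for rank, $\cl$ for closure, and $\log$ for the natural logarithm. For a positive integer $q$, a set $S$ is \emph{$q$-sparse} if $|A|\le q\,r(A)$ for all $A\subseteq S$. Besides Hall's theorem and Chernoff's bound, we use the following facts.

\begin{enumerate}
\item[(T1)] (Edmonds \cite{Ed}.) A set is a union of $q$ independent sets if and only if it is $q$-sparse.
\item[(T2)] (Aharoni--Berger \cite[Theorem 8.9]{AB}.) A set that is $q$-sparse in each of two matroids is a union of $2q$ common independent sets.
\item[(T3)] (Rado \cite{Ra}.) Sets $S_1,\dots,S_d$ in a matroid have an independent system of distinct representatives if, for every $a$, the union of any $a$ of them has rank at least $a$.
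\item[(T4)] (Freedman \cite{Fr}; see \cite[Theorem 1.1]{Tr}.) Suppose a martingale has increments bounded above by $R$, and its conditional variances always sum to at most $V$. Then it exceeds its initial value by $s>0$ or more, at some time, with probability at most $\exp\bigl(-s^2/(2V+2Rs/3)\bigr)$.
\item[(T5)] If $X$ and $I$ are disjoint independent sets, there is an injection $\pi\colon X\cap\cl(I)\to I$ such that $I-\pi(x)+x$ is independent for each $x\in X\cap\cl(I)$.
\end{enumerate}
Fact (T5) follows from Hall's theorem, because each subset of $X\cap\cl(I)$ is spanned by the elements of $I$ in its fundamental circuits.

\section{The rounding procedure}\label{sec:round}

The base polytope of a loopless matroid $M$ on $E$ is
\[
P(M)=\{z\in\R_{\ge0}^E:\ z(A)\le r(A)\text{ for all }A\subseteq E,\ \ z(E)=r(E)\},
\]
where $z(A)=\sum_{e\in A}z(e)$. Let $z\in qP(M)$ for a positive integer $q$. A set $A$ is \emph{tight} for $z$ if $z(A)=q\,r(A)$. By submodularity, unions and intersections of tight sets are tight. If $A$ is tight, then $\cl(A)$ is tight and $z$ vanishes on $\cl(A)\setminus A$.

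A \emph{chain} always means a chain of flats $\emptyset=G_0\subsetneq G_1\subsetneq\dots\subsetneq G_c=E$. Its \emph{layers} are the sets $G_j\setminus G_{j-1}$. For a chain $\G$, let $\nu_F(\G)$ be the number of layers that meet the set $F$. Elements taken from distinct layers are independent, so
\begin{equation}\label{eq:nu}
\nu_F(\G)\le r(F).
\end{equation}

\begin{lem}\label{lem:face}
Let $z\in qP(M)$, and take a maximal chain of flats tight for $z$. Suppose that $v\in\R^E$ vanishes wherever $z$ does and has sum zero on every layer. Then $z\pm\delta v\in qP(M)$ for all small $\delta>0$.
\end{lem}

\begin{proof}
It suffices to show that $v(A)=0$ for each tight set $A$. Let $G\subsetneq G'$ be consecutive flats of the chain. The flat $\cl(G\cup(A\cap G'))$ is tight, so by maximality it equals $G$ or $G'$. In the first case $A$ misses the layer $G'\setminus G$. In the second case $z$, and hence $v$, vanishes on the part of this layer outside $A$. In both cases $v(A\cap(G'\setminus G))=0$.
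\end{proof}

\subsection{Stages}
Let $M_1,M_2$ be matroids of rank $n$ on $E$, and suppose that in each of them $E$ is a disjoint union of $k$ bases. We construct a partition of $E$ into bases of $M_1$ and a partition into bases of $M_2$. The two partitions will agree outside a small set $W$.

The set $W$ starts empty and only grows. Its elements are called \emph{released}, and all other elements are called \emph{linked}. We also keep a counter $\kappa$, sets $U_1,U_2\subseteq E$ of unused elements, and a chain $\G_i$ in each $M_i$. Flats are always flats of the original matroids on $E$. We maintain two conditions:
\begin{enumerate}
\item[(a)] $\one_{U_i}\in\kappa P(M_i)$, and every flat of $\G_i$ is tight for $\one_{U_i}$;
\item[(b)] $U_1\setminus W=U_2\setminus W$.
\end{enumerate}
Initially $\kappa=k$ and $U_1=U_2=E$, and the $\G_i$ are any chains satisfying (a).

While $\kappa\ge2$ we perform a \emph{stage}. Write $y_i=\one_{U_i}-x_i$, and consider the polytope
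\[
Q=\bigl\{(x_1,x_2):\ x_i\in P(M_i),\ \ y_i\in(\kappa-1)P(M_i),\ \ x_1(e)=x_2(e)\text{ for all }e\notin W\bigr\}.
\]
We start at the point $x_i=\one_{U_i}/\kappa$, which lies in $Q$. For each $i$ we keep an \emph{$x_i$-chain} and a \emph{$y_i$-chain}, consisting of flats tight for $x_i$ and for $y_i$ respectively. Both start equal to $\G_i$. Two operations are allowed.
\begin{itemize}
\item \emph{Release} an element: add it to $W$. This can only enlarge $Q$, and the current point does not move.
\item \emph{Settle}: move to a vertex of the smallest face of $Q$ containing the current point. Then extend each of the four chains to a maximal chain of tight flats.
\end{itemize}
Under both operations tight sets stay tight, and coordinates equal to $0$ or $1$ keep their values.

The stage ends at an integral point, so that $x_i=\one_{T_i}$ for a basis $T_i\subseteq U_i$ of $M_i$. We output $(T_1,T_2)$, remove $T_i$ from $U_i$, replace $\G_i$ by the final $y_i$-chain, and decrease $\kappa$ by one. Conditions (a) and (b) are preserved. When $\kappa=1$, each $U_i$ is a basis and we output $(U_1,U_2)$.

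Every output pair satisfies $T_1\setminus W=T_2\setminus W$. Consequently,
\begin{equation}\label{eq:output}
\text{at the end, $E\setminus W$ is partitioned into $k$ common independent sets.}
\end{equation}

For a stage and a set $F\subseteq E$, define the \emph{growth}
\[
g(F)=\sum_{i=1,2}\bigl(\nu_F(\text{final $y_i$-chain})-\nu_F(\G_i)\bigr),
\]
where $\G_i$ is the chain at the start of the stage. For fixed $F$, the sum of $g(F)$ over all stages telescopes, so it is bounded by \eqref{eq:nu}. We will bound the number of releases in terms of the growth.

\subsection{Phases and threads}
Each stage is divided into \emph{phases}. A coordinate $x_i(e)$ is \emph{fractional} if $0<x_i(e)<1$. In that case $y_i(e)=1-x_i(e)$ is fractional too. At the start of a phase, let $Z$ be the set of linked elements whose coordinates are fractional. The set $Z$ stays fixed during the phase. At any moment of the phase put
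\[
t=\sum_{i=1,2}\bigl(\nu_Z(\text{current $y_i$-chain})-\nu_Z(\G_i)\bigr).
\]
If a layer of $\G_i$ contains $m$ layers of the $y_i$-chain that meet $Z$, then it contributes $\max(m-1,0)$ to $t$. This contribution cannot decrease when $Z$ is enlarged or the $y_i$-chain is extended. Hence
\begin{equation}\label{eq:t}
t\le g(F)\qquad\text{whenever }Z\subseteq F.
\end{equation}

We describe the fractional coordinates by a multigraph. There is one \emph{variable} for each linked fractional element, and one for each pair $(i,e)$ with $e\in W$ and $x_i(e)$ fractional. The \emph{nodes} are the following layers, provided they contain a fractional coordinate of the corresponding vector:
\begin{itemize}
\item all layers of the $x_1$-chain and of the $x_2$-chain;
\item those layers of the $y_1$-chain and of the $y_2$-chain that are disjoint from $Z$.
\end{itemize}
Layers of different chains count as different nodes. Every layer has an integer sum, so every node contains at least two variables.

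A linked variable lies in $Z$. It therefore belongs to exactly two nodes, an $x_1$-layer and an $x_2$-layer. A variable $(i,e)$ belongs to an $x_i$-layer and to at most one other node, a $y_i$-layer. So we may regard the variables as edges, some of which have only one end. This multigraph is bipartite, with the $x_1$- and $y_2$-layers on one side and the $x_2$- and $y_1$-layers on the other.

Call two variables \emph{consecutive} if they are the two variables of a node of degree two. The connected classes of this relation are called \emph{threads}. A thread is either a path of variables or an even cycle whose nodes all have degree two.

\begin{lem}\label{lem:threads}
Immediately after settling, there are at most $3t$ threads and at most $6n$ variables.
\end{lem}

\begin{proof}
Let $K$ be the space of real assignments to the variables that have sum zero at every node. An element of $K$ defines vectors $v_1,v_2\in\R^E$, supported on fractional coordinates and equal outside $W$.

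We claim that $\dim K\le t$. Inside each layer of $\G_i$ that meets $Z$, require $v_i$ to have sum zero on all but one of the $y_i$-layers that meet $Z$. These are $t$ linear equations in total. Suppose they hold. Each layer of $\G_i$ is a union of $x_i$-layers, so $v_i$ has sum zero on it. Hence $v_i$ also has sum zero on the omitted $y_i$-layer. Thus $v_i$ has sum zero on every $x_i$-layer and every $y_i$-layer. By Lemma~\ref{lem:face}, both points $(x_1,x_2)\pm\delta(v_1,v_2)$ lie in $Q$ for small $\delta$. We are at a vertex, so $v_1=v_2=0$. This proves the claim.

There are at most $4n$ nodes and $t\le2n$, so there are at most $6n$ variables.

Suppose there are $h$ threads and $h'$ nodes of degree at least three. Each thread has at most two incidences with such nodes, so $3h'\le2h$. On each thread take the vector with alternating entries $\pm1$. These $h$ vectors are linearly independent and have sum zero at every node of degree two. Therefore $t\ge\dim K\ge h-h'\ge h/3$.
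\end{proof}

In particular, once no linked element is fractional, we can finish the stage without further releases. We start a phase with $Z=\emptyset$ and settle. Then $t=0$, so there are no threads and the point is integral.

\begin{lem}\label{lem:segment}
Suppose that we settle and then release two linked elements $e,e'$ of a thread. Let $S$ be the set of variables on a stretch of this thread strictly between $e$ and $e'$. For the rest of the phase, no linked variable in $S$ shares a thread with a linked variable outside $S$.
\end{lem}

\begin{proof}
Releasing $e$ replaces its variable by $(1,e)$ and $(2,e)$. Since $e\in Z$, no $y$-layer containing $e$ is a node during this phase. So each of the two new variables has only one end. The same holds for $e'$. The stretch, together with one copy of $e$ and one copy of $e'$, is therefore a connected component of the multigraph.

Later operations cannot join this component to anything else. Layers only shrink, no coordinate becomes fractional, and each variable of $S$ already has two ends. If a variable of $S$ is released later in the phase, its two copies again have one end each.
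\end{proof}

Now suppose that during a phase some linked elements are designated \emph{available}, and that the set of available elements only shrinks. A \emph{round} is the following operation. Settle, and list each thread in order, starting anywhere if it is a cycle. For each listed thread in turn, release its first available element, then its last available element, and then a median of its remaining available elements. Availability is checked at the moment of each release, and a release is skipped if there is no available element.

\begin{lem}\label{lem:rounds}
If $Z\subseteq F$, a round releases at most $9g(F)$ elements. If every thread listed in some round has fewer than $2^h$ available elements, then after $h$ rounds, counting that one, no available element is fractional.
\end{lem}

\begin{proof}
The first statement follows from Lemma~\ref{lem:threads} and \eqref{eq:t}. After a round, the available elements of a listed thread lie in two stretches between newly released elements. Each stretch has at most half of the original number. By Lemma~\ref{lem:segment}, different stretches never rejoin during the phase. So the largest number of available elements on a thread is at least halved in each round.
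\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Put $n=\lceil|E|/k\rceil$. Add $kn-|E|$ new elements as coloops to both matroids, and then truncate both to rank $n$. The enlarged ground set is still $k$-sparse in both. By (T1) it is a disjoint union of $k$ bases in each, so the procedure applies. Start with the chains $\emptyset\subsetneq E$.

In each stage, start a phase in which every linked element is available, and write $g=g(E)$. Settle. On each thread release the first linked element, the last one, and every $k$th one. By Lemma~\ref{lem:threads}, this releases at most $6g+6n/k$ elements. By Lemma~\ref{lem:segment}, every later thread in the phase has fewer than $k$ linked elements. After $\lceil\log_2k\rceil$ rounds no linked element is fractional, and we finish the stage.

The sum of $g$ over all stages is at most $2n$, by \eqref{eq:nu}. Hence
\[
|W|\le 6n+2n\bigl(6+9\lceil\log_2k\rceil\bigr)\le18n\log_2(4k).
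\]
The theorem follows from \eqref{eq:output} on deleting the added elements. \qed

\section{Covering: proof of Theorem~\ref{A}}

We return to Rota's setting and assume that $n$ is large. A small uncovered set may still be expensive to cover, because it can be concentrated in one flat or in one row. We deal with flats first.

\begin{prop}\label{prop:sparse}
There is a partition $E=I_1\cup\dots\cup I_n\cup W$ in which each $I_j$ is rainbow and independent, and $W$ is a union of $O(\log^2n)$ independent sets.
\end{prop}

\begin{proof}
Run the procedure of Section~\ref{sec:round} with $k=n$, with $M_1=M$, and with $M_2$ the partition matroid of the rows. Let $\G_1$ start as $\emptyset\subsetneq E$, and let $\G_2$ be a chain whose layers are the rows. The chain $\G_2$ has $n$ layers, so it is never extended. By \eqref{eq:nu}, for every $F\subseteq E$,
\begin{equation}\label{eq:local}
\sum_{\text{stages}}g(F)\le r(F).
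\end{equation}
Here and below, ranks and sparsity refer to $M$.

Put $h=\lfloor2\log_2n\rfloor+1$ and $\beta=18h$. We sort the released elements into sets $W_1,W_2,\dots$, which start empty and are kept from stage to stage. Each stage consists of phases $s=1,2,\dots$, continued until no linked element is fractional. Phase $s$ consists of $h$ rounds. In it, a linked element $e$ is available if $W_s+e$ is $\beta$-sparse, and each released element is added to $W_s$.

Since $|E|<2^h$, Lemma~\ref{lem:rounds} shows that no available element is fractional at the end of a phase. Every linked element is available while $W_s$ is empty, and only finitely many $W_s$ can be nonempty. So each stage terminates.

Now consider the sets $W_s$ at the end of the whole procedure. Each is $\beta$-sparse. Let $A_s$ be the union of all $A\subseteq W_s$ with $|A|=\beta r(A)$. By submodularity, $|A_s|=\beta r(A_s)$. Put $F_s=\cl(A_s)$ and $F_0=E$. Then
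\begin{equation}\label{eq:rank}
r(F_s)\le|W_s|/\beta.
\end{equation}

Suppose a linked element $e$ was unavailable at some moment of a phase $s$. Then some $A\subseteq W_s$ satisfies $|A|+1>\beta r(A+e)$. This forces $|A|=\beta r(A)$ and $e\in\cl(A)$, so $e\in F_s$. It follows that, in every stage, the set $Z$ of phase $s$ is contained in $F_{s-1}$. By Lemma~\ref{lem:rounds} and \eqref{eq:local},
\[
|W_s|\le9h\sum_{\text{stages}}g(F_{s-1})\le9h\,r(F_{s-1}).
\]
Together with \eqref{eq:rank}, this gives $r(F_s)\le r(F_{s-1})/2$. Hence $W_s$ is empty for $s>\lfloor\log_2n\rfloor+1$. By (T1), each $W_s$ is a union of $\beta$ independent sets. The proposition follows from \eqref{eq:output}.
\end{proof}

The set $W$ may still be concentrated in a few rows. We now insert its elements into the sets $I_j$, which we call \emph{columns}, and discard randomly chosen elements instead. This step uses the independence of the rows.

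\begin{proof}[Proof of Theorem~\ref{A}]
Take the partition of Proposition~\ref{prop:sparse}. Split $W$ into $b=O(\log^2n)$ independent \emph{batches}, each of size at most $n/4$. We treat the batches one after another. The columns will remain disjoint, rainbow and independent. Discarded elements are collected in a set $D$ and never used again.

Consider a batch $X$. The number of columns that miss a row $B_a$ equals the number of elements of $B_a$ outside the columns. So we can give each $w\in X$ a \emph{receiver}: a column $I_{j(w)}$ that misses the row of $w$, with distinct receivers for elements of the same row. For every column $I_l$ that is not a receiver, fix an injection $\pi_l\colon X\cap\cl(I_l)\to I_l$ as in (T5).

Process the elements $w\in X$ in turn. Let $B_a$ be the row of $w$. For the current column $I_{j(w)}$, fix an injection $\pi'\colon B_a\cap\cl(I_{j(w)})\to I_{j(w)}$ as in (T5). Choose $I_l$ uniformly among the columns that are not receivers and have not yet been chosen in this batch. There are at least $n/2$ of them. Then do the following.
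\begin{enumerate}
\item[(1)] If $I_l$ contains an element $u$ of $B_a$, move $u$ to $I_{j(w)}$. If $\pi'(u)$ is defined, discard it from $I_{j(w)}$.
\item[(2)] Put $w$ into $I_l$. If $\pi_l(w)$ is defined and is still in $I_l$, discard it.
\end{enumerate}
Both columns remain rainbow and independent. After all the batches, the columns cover $E\setminus D$.

Let $Y$ be a flat of rank $\rho\ge1$, or a row, in which case put $\rho=1$. At all times, every column contains at most $\rho$ elements of $Y$. We bound the conditional probabilities, given the past, of discarding an element of $Y$.

In step (1), distinct choices of $l$ give distinct elements $u$, and $\pi'$ is injective. So an element of $Y$ is discarded with probability at most $2\rho/n$. Over a batch these probabilities sum to at most $\rho/2$.

In step (2), the probability is at most $\frac2n|\{l:\pi_l(w)\in Y\}|$. Each $\pi_l$ is injective, so over a batch these probabilities sum to at most $\frac2n\cdot n\rho=2\rho$.

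Fix one of the two types of step, and let $S$ be the total number of elements of $Y$ discarded by steps of that type. Then $S$ is a sum of indicators whose conditional probabilities always sum to at most $2\rho b$. An indicator $\xi$ with conditional probability $p$ has conditional expectation $\Ex[\exp\xi]\le\exp(2p)$. Applying this successively gives $\Ex[\exp S]\le\exp(4\rho b)$, and so
\[
\Pr\bigl[S\ge4\rho(b+\log n)\bigr]\le n^{-4\rho}.
\]

There are $n$ rows and at most $n^{2\rho}$ flats of rank $\rho$. By a union bound, with positive probability $|D\cap Y|\le\gamma\rho$ for every such $Y$, where $\gamma=\lceil8(b+\log n)\rceil$. Then $D$ is $\gamma$-sparse both in $M$ and in the partition matroid of the rows. By (T2), it is a union of $2\gamma$ rainbow independent sets.

Thus $E$ is covered by $n+2\gamma=n+O(\log^2n)$ rainbow independent sets. Each of them extends greedily to a transversal basis, because every row is a basis.
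\end{proof}

\section{Packing: proof of Theorem~\ref{B}}

Assume that $n$ is large, and put $\lambda=(\log n)^{2/3}$. Call a probability \emph{negligible} if it is $\exp(-\Omega(\lambda^2))$. A sum of polynomially many negligible probabilities is negligible.

We grow transversals, again called \emph{columns}, one row at a time. Every element of $E$ receives an independent uniform \emph{label} in the circle $\R/\mathbb Z$. Different groups of columns will take their elements from disjoint arcs of labels.

\subsection{Distributing one row}

\begin{lem}\label{lem:row}
Let $B$ be a set of $n$ elements with independent uniform labels. Let $(Y_j)$ be a family of at most $n$ subsets of $B$, each of size $d$. Let $\Delta\ge4\lambda^6$, and let $A$ be an arc of length $(\Delta+2\lambda^3\sqrt\Delta)/d\le1$. There is a rule, using the labels and further independent randomness, that chooses elements $y_j\in Y_j$ with the following properties.
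\begin{enumerate}
\item[(i)] Each $y_j$ is uniform on $Y_j$.
\item[(ii)] For $j\ne j'$ and any $z,z'$, we have $\Pr[y_j=z,\ y_{j'}=z']\le4/(d\Delta)$.
\item[(iii)] If every element lies in at most $\Delta$ of the sets $Y_j$, then, except with negligible probability, the $y_j$ are distinct and have labels in $A$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Weights.} Put $b=\lambda\sqrt\Delta$ and $D=\lceil\Delta+4b\rceil$. For $i\ge1$ let $\rho_i=b+\max(D-i,0)$ and
\[
a_i=\begin{cases}1-\lambda/\sqrt{\rho_i},&i\le D,\\ a_D(1-1/b)^{i-D},&i>D,\end{cases}
\qquad s_i=\sum_{i'\ge i}a_{i'},\qquad q_i=\frac{a_i}{s_1},\qquad p_i=\frac{a_i}{s_i}.
\]
The sequence $(a_i)$ is nonincreasing, and $1/2\le a_i\le1$ for $i\le D$. We have $s_i=ba_i$ for $i\ge D$, and $s_i\ge\rho_i/2$ for $i\le D$. Since $D\le4\Delta$, we also have $s_1\ge D-2\lambda\sqrt D\ge\Delta$. So for all $i$,
\begin{equation}\label{eq:weights}
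p_i\le\frac2{\rho_i}\le\frac12,\qquad q_i\le\frac{1-\lambda/\sqrt{\rho_i}}{\Delta}.
\end{equation}

\emph{The rule.} Visit the elements of $B$ in cyclic order of their labels, starting at the beginning of $A$ and going round repeatedly. Say that $j$ is \emph{waiting} until $y_j$ has been chosen. At a visit to $e$, for each $j$ with $e\in Y_j$, let $i(j)$ be the number of visits so far to elements of $Y_j$, including this one. Each such $j$ that is waiting chooses $e$ with probability $p_{i(j)}$. If these probabilities sum to at most $1$, the choices are made mutually exclusive. Otherwise they are made independently, and we say that there is an \emph{overflow}.

Condition on the labels. Then $j$ chooses at its $i$th visit with probability $p_i\prod_{i'<i}(1-p_{i'})=q_i$. This does not depend on the labels. By symmetry of the labels, the element of $Y_j$ seen at the $i$th visit is uniform. This proves (i).

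Continue to condition on the labels. At any visit, the probability that no member of a given waiting set chooses is at most the product of their individual probabilities of not choosing. So at any fixed visit, for any set $S$ of indices,
\begin{equation}\label{eq:neg}
\Pr[\text{all $j\in S$ are waiting}]\le\prod_{j\in S}\Pr[\text{$j$ is waiting}].
\end{equation}

Next, prescribe the visits at which $j$ and $j'$ choose, and multiply the conditional probabilities visit by visit. Each factor is at most the corresponding factor for two independent processes, with one possible exception. This is the visit at which one of them chooses and the other continues to wait. There we lose a factor of at most $2$, since all $p_i\le1/2$. Thus, given the labels,
\[
\Pr[y_j=z,\ y_{j'}=z']\le2\Pr[y_j=z]\Pr[y_{j'}=z'].
\]
The last factor is zero or has the form $\sum_{m\ge0}q_{i+md}$. Since $(q_i)$ is nonincreasing with sum $1$, this is at most $q_i+1/d\le2/\Delta$. Averaging over the labels and using (i) proves (ii).

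For (iii), note that the expected number of labels of $Y_j$ in $A$ is $\Delta+2\lambda^2b\le2\Delta$. Apply Chernoff's bound to $A$ and to its initial arcs of lengths $1/d,2/d,\dots$. Except with negligible probability, for every $j$ and every initial arc of $A$, the number of labels of $Y_j$ in the arc is within $b$ of its expectation. Fix labels with this property.

Each $j$ has at least $\Delta+2\lambda^2b-b\ge D+\lambda^2b$ visits during the first pass through $A$. So it is still waiting after this pass with probability at most $(1-1/b)^{\lambda^2b}\le\exp(-\lambda^2)$.

Consider a visit to an element $e$ during this pass. The numbers $i(j)$ with $e\in Y_j$ differ by at most $2b$. If $\rho$ is the least of the numbers $\rho_{i(j)}$, they therefore all lie in $[\rho,3\rho]$. Let
\[
H=\sum_{j:\,e\in Y_j}p_{i(j)}\,\one[\text{$j$ is waiting}],\qquad \eta=\frac{\lambda}{\sqrt{3\rho}},\qquad\theta=\frac{\eta\rho}4.
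\]
By \eqref{eq:weights}, we have $\Ex H=\sum_jq_{i(j)}\le1-\eta$ and $\theta p_{i(j)}\le\eta/2$. Write $\exp(\theta H)$ as a product over $j$, expand it, and apply \eqref{eq:neg}. This gives
\[
\Ex\exp(\theta H)\le\prod_j\Bigl(1+\bigl(\exp(\theta p_{i(j)})-1\bigr)\Pr[\text{$j$ is waiting}]\Bigr)\le\exp\bigl(\theta(1+\eta/2)(1-\eta)\bigr).
\]
Hence $\Pr[H>1]\le\exp(-\theta\eta/2)=\exp(-\lambda^2/24)$. So, except with negligible probability, every $j$ chooses during the first pass through $A$, and no overflow occurs in that pass. This proves (iii).
\end{proof}

\subsection{Completing one column}
The next lemma is a version of the sampling argument of Dong and Geelen \cite{DG}.

\begin{lem}\label{lem:finish}
Take $d\le n$ disjoint bases of a matroid of rank $d$. Keep each element independently with probability $\theta=20(\log n)/d\le1$. With probability at least $1-n^{-7}$, the kept elements contain a transversal basis.
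\end{lem}

\begin{proof}
Fix $a\ge1$ of the bases and expose them one at a time. Suppose the elements kept so far have rank $d-s$. The next basis contains $s$ elements that are independent over them, and each of these that is kept raises the rank by one. So the final rank deficiency is stochastically dominated by a binomial variable with parameters $d$ and $(1-\theta)^a$.

The rank is less than $a$ exactly when the deficiency is at least $a'=d-a+1$. By (T3), the failure probability is at most
\[
\sum_{a=1}^d\binom da\binom d{a'}(1-\theta)^{aa'}\le\sum_{a=1}^d\bigl(d^2\exp(-\theta d/2)\bigr)^{\min(a,a')}\le n^{-7}.
\]
Here we used that both binomial coefficients are at most $d^{\min(a,a')}$, and that $\max(a,a')\ge d/2$.
\end{proof}

\subsection{The schedule}
Choose an integer $L$ with $4\lambda^3\sqrt n\le n/2^L<8\lambda^3\sqrt n$, and put
\[
\varepsilon=\frac{400\log^3n}{\sqrt n},\qquad m=\Bigl\lfloor\frac{(1-\varepsilon)n}{2^L}\Bigr\rfloor,\qquad k=2^Lm,\qquad\alpha_i=\frac{k}{2^in}\quad(1\le i\le L).
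\]
Then $k=n-O(\sqrt n\log^3n)$ and $2^{-i-1}\le\alpha_i\le(1-\varepsilon)2^{-i}$. We will construct $k$ disjoint transversal bases.

Choose disjoint arcs $A_1,\dots,A_L,A_*$, where $A_i$ has length $\alpha_i+6\lambda^3/\sqrt n$ and $A_*$ has length $40m(\log n)/n$. This is possible because $\lambda^3=\log^2n$ and $L\le\log n$, so the lengths sum to at most $1-\varepsilon+326(\log^3n)/\sqrt n<1$.

Give every row and every column an \emph{address} in $\{0,1\}^L$. Each address gets $m$ columns, and either $\lfloor n/2^L\rfloor$ or $\lceil n/2^L\rceil$ rows. A \emph{team of level $i$} consists of the $\alpha_in$ columns whose addresses begin with a given string of $i$ digits.

For $i=1,\dots,L$ in turn, each team of level $i$ processes, in a fixed order, the rows whose addresses first differ from its string in digit $i$. After level $L$, each column has processed all rows except those with its own address.

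Throughout level $i$, including its end, the number $d$ of rows that a team has not yet processed is at least $2^{L-i}\lfloor n/2^L\rfloor\ge n/2^{i+1}$. Hence
\begin{equation}\label{eq:d}
\alpha_id\ge\frac{n}{4^{L+1}}\ge4\lambda^6,\qquad\frac{\alpha_i}d\le\frac2n.
\end{equation}

Column $j$ holds an independent set $I_j$, with one element from each row it has processed. For each unprocessed row $B_c$ it also holds a set $Y_{j,c}\subseteq B_c$ that is a basis of $M/I_j$. Thus $|Y_{j,c}|=d$. Initially $I_j=\emptyset$ and $Y_{j,c}=B_c$.

A team of level $i$ processes a row $B_c$ as follows. For each of its columns $j$ and each other unprocessed row $B_{c'}$, apply (T5) in $M/I_j$. This gives a bijection $\pi_{j,c'}\colon Y_{j,c}\to Y_{j,c'}$ such that $Y_{j,c'}-\pi_{j,c'}(y)+y$ is a basis of $M/I_j$ for every $y$. Then apply Lemma~\ref{lem:row} to the sets $Y_{j,c}$, with fresh auxiliary randomness, with
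\[
\Delta=\alpha_id+\lambda\sqrt{\alpha_id},
\]
and with an arc contained in $A_i$. By \eqref{eq:d}, we have $\Delta\ge4\lambda^6$, and the required arc length is at most $\alpha_i+4\lambda^3\sqrt{\alpha_i/d}\le\alpha_i+6\lambda^3/\sqrt n$. Finally, add the chosen element $y_j$ to $I_j$, and delete $\pi_{j,c'}(y_j)$ from each $Y_{j,c'}$.

The process is defined whether or not the columns stay disjoint. The schedule has the following property. At each earlier level, all columns of a team belonged to a single larger team, whose members had all processed the same rows. So the history of a team is determined by the labels of the rows it has processed and by auxiliary randomness. Consequently,
\begin{equation}\label{eq:fresh}
\text{the labels of a team's unprocessed rows are independent of its history.}
\end{equation}
This holds even though other teams may already have used those labels. In particular, Lemma~\ref{lem:row} applies conditionally on the history of the team.

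\begin{lem}\label{lem:load}
Fix a team $J$ of level $i$ and a moment of level $i$, possibly its end, at which $J$ has $d_0$ unprocessed rows. Fix an element $e$ of an unprocessed row $B_c$. Except with negligible probability,
\[
|\{j\in J:e\in Y_{j,c}\}|\le\alpha_id_0+\lambda\sqrt{\alpha_id_0}.
\]
\end{lem}

\begin{proof}
Write $\alpha=\alpha_i$. Follow the history of $J$ from the start, through the larger teams that contain it. When $d$ rows are unprocessed, let $N_d$ be the number of $j\in J$ with $e\in Y_{j,c}$, and put $X_d=N_d/d$. Thus $X_n=\alpha$.

Let $K=N_d-N_{d-1}$. For each of the $N_d$ columns counted, exactly one of its $d$ possible choices causes $e$ to be deleted. Condition on the history so far. By \eqref{eq:fresh} and Lemma~\ref{lem:row}(i) and (ii),
\[
\Ex K=X_d,\qquad\Ex K^2\le\frac{N_d}d+\frac{4N_d^2}{d\Delta},
\]
where $\Delta\ge\alpha d$ is the parameter used at this step. Since
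\[
X_{d-1}-X_d=\frac{X_d-K}{d-1},
\]
the sequence $X_n,X_{n-1},\dots,X_{d_0}$ is a martingale.

Stop it when it first exceeds $2\alpha$. Before that time $\Ex K^2\le18\alpha$. So the increments of the stopped martingale are at most $2\alpha/d_0$, and its conditional variances sum to at most
\[
18\alpha\sum_{d>d_0}(d-1)^{-2}\le36\alpha/d_0.
\]
Put $s=\lambda\sqrt{\alpha/d_0}$. By \eqref{eq:d}, we have $s\le\alpha\le1$. So if $X_{d_0}>\alpha+s$, the stopped martingale also exceeds $\alpha+s$. By (T4), this has probability at most $\exp(-\lambda^2/74)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Apply Lemma~\ref{lem:load}, Lemma~\ref{lem:row}(iii) and a union bound. Except with negligible probability, whenever a team of level $i$ processes a row, its columns choose distinct elements with labels in $A_i$.

It remains to complete the columns. Consider the team of $m$ columns with a given address, and the $d$ rows with that address. By Lemma~\ref{lem:load}, except with negligible probability, each element of these rows lies in at most $2md/n$ of the team's sets $Y_{j,c}$. Condition on such a history of the team.

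Independently for each element of these rows with label in $A_*$, offer it to at most one column of the team. Each column $j$ whose set $Y_{j,c}$ contains the element receives the offer with probability $n/(2md)$. By \eqref{eq:fresh}, a fixed column $j$ is offered each element of its sets $Y_{j,c}$ independently, with probability
\[
\frac{40m\log n}{n}\cdot\frac n{2md}=\frac{20\log n}d.
\]
These sets are $d$ disjoint bases of $M/I_j$. By Lemma~\ref{lem:finish}, with probability at least $1-n^{-7}$ the offered elements contain a set that completes $I_j$ to a transversal basis of $M$.

With probability $1-o(1)$, all of these events hold for all teams and all columns. Each row is used by exactly one team at each level $i$, which takes labels in $A_i$, and by one team in the final step, which takes labels in $A_*$. These arcs are disjoint. So the $k$ transversal bases are disjoint.
\end{proof}

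\begin{thebibliography}{99}

\bibitem{AB} R. Aharoni and E. Berger, \emph{The intersection of a matroid and a simplicial complex}, Trans. Amer. Math. Soc. 358 (2006), 4895--4917.

\bibitem{AK} R. Aharoni and D. Kotlar, \emph{A weak version of Rota's basis conjecture for odd dimensions}, arXiv:1110.1830.

\bibitem{AMPSZ} S. Arndt, B. Moseley, K. Pruhs, C. Swamy and M. Zlatin, \emph{Approximation algorithms for matroid-intersection coloring with applications to Rota's basis conjecture}, arXiv:2604.03735.

\bibitem{BKPS} M. Buci\'c, M. Kwan, A. Pokrovskiy and B. Sudakov, \emph{Halfway to Rota's basis conjecture}, Int. Math. Res. Not. (2020); arXiv:1810.07462.

\bibitem{CW} I. R. Cohen and D. Wajc, \emph{Randomized online matching in regular graphs}, Proc. ACM--SIAM Symposium on Discrete Algorithms, 2018.

\bibitem{DG} S. Dong and J. Geelen, \emph{Improved bounds for Rota's basis conjecture}, Combinatorica 39 (2019); arXiv:1709.00075.

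\bibitem{Dr} A. A. Drisko, \emph{On the number of even and odd Latin squares of order $p+1$}, Adv. Math. 128 (1997), 20--35.

\bibitem{Ed} J. Edmonds, \emph{Minimum partition of a matroid into independent subsets}, J. Res. Nat. Bur. Standards 69B (1965), 67--72.

\bibitem{Er} E. Ercan, \emph{Rota's basis conjecture in dimension and characteristic $p$}, arXiv:2612.11136.

\bibitem{Fr} D. A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. 3 (1975), 100--118.

\bibitem{Gl} D. G. Glynn, \emph{The conjectures of Alon--Tarsi and Rota in dimension prime minus one}, SIAM J. Discrete Math. 24 (2010), 394--399.

\bibitem{GRSZ} F. Grandoni, R. Ravi, M. Singh and R. Zenklusen, \emph{New approaches to multi-objective optimization}, Math. Program. 146 (2014).

\bibitem{HR} R. Huang and G.-C. Rota, \emph{On the relations of various conjectures on Latin squares and straightening coefficients}, Discrete Math. 128 (1994), 225--236.

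\bibitem{LOSZ} A. Linhares, N. Olver, C. Swamy and R. Zenklusen, \emph{Approximate multi-matroid intersection via iterative refinement}, Math. Program. 183 (2020).

\bibitem{MS} R. Montgomery and L. Sauermann, \emph{Asymptotically-tight packing and covering with transversal bases in Rota's basis conjecture}, arXiv:2508.05601.

\bibitem{Onn} S. Onn, \emph{A colorful determinantal identity, a conjecture of Rota, and Latin squares}, Amer. Math. Monthly 104 (1997), 156--159.

\bibitem{Po} A. Pokrovskiy, \emph{Rota's basis conjecture holds asymptotically}, arXiv:2008.06045.

\bibitem{Ra} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. 13 (1942), 83--89.

\bibitem{Tr} J. A. Tropp, \emph{Freedman's inequality for matrix martingales}, Electron. Commun. Probab. 16 (2011), 262--270.

\end{thebibliography}

\end{document}
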